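\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}[Theorem]
\newtheorem*{IntroTheorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hB}{\hat h^{\overline B}_L}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sz}{\mathsf{z}}

\begin{document}
\title[A Lehmer-type bound over a finitely generated field]
{A Lehmer-type bound for the canonical height of subvarieties
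of an abelian variety over a finitely generated field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{canonical height, abelian variety, finitely generated field,
Bogomolov's conjecture, Lehmer's problem}
\maketitle

\section*{Introduction}
Moriwaki \cite{Mo2} attached a canonical height to the subvarieties of an
abelian variety over a finitely generated field. He proved that, for a big
polarization, it vanishes exactly on the torsion cosets, that is, on the
translates of abelian subvarieties by torsion points. Here we replace the
vanishing of the height by an inequality in the degree of the field of
definition. The exponent in this inequality is the same in every dimension.

Fix a finitely generated field $K$ of characteristic zero, a big polarization
$\overline B$ of $K$, an abelian variety $A$ over $K$ and a symmetric ample
line bundle $L$ on $A$. For a subvariety $X$ of $A_{\Kb}$, write $\hB(X)$ for
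its canonical height and $D(X)$ for the number of its conjugates over $K$.
We say that $x\in A(\Kb)$ \emph{comes from $\Qb$} if a positive multiple of
$x$ lies in $\varphi(A_0(\Qb))$, for some abelian variety $A_0$ over $\Qb$
and some homomorphism $\varphi:(A_0)_{\Kb}\to A_{\Kb}$.

\begin{IntroTheorem}[cf.\ Theorem~\ref{thm:main}]
For all $\epsilon>0$ and $d_0\geq1$ there is $c>0$ with the following
property. For a subvariety $X$ of $A_{\Kb}$ with $\deg_LX\leq d_0$, each of
the conditions \textup{(2)} and \textup{(3)} implies \textup{(1)}.
\begin{enumerate}
\item $X$ is the translate of an abelian subvariety by a point that comes
from $\Qb$.
\item The points $x\in X(\Kb)$ with $\hB(x)\leq c\,D(X)^{-2-\epsilon}$ are
Zariski dense in $X$.
\item $\hB(X)\leq c\,D(X)^{-2-\epsilon}$.
\end{enumerate}
If no simple factor of $A_{\Kb}$ is defined over $\Qb$, then \textup{(1)}
says that $X$ is a torsion coset, and the three conditions are equivalent.
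\end{IntroTheorem}

In particular $\hB(x)\geq c\,[K(x):K]^{-2-\epsilon}$ for every point that
does not come from $\Qb$. For the other points the question is Lehmer's
problem over number fields, which we do not touch. The theorem is deduced
from the following bound for the geometric N\'eron--Tate height $\hat h$.

\begin{IntroTheorem}[cf.\ Theorem~\ref{thm:geom}]
Let $F$ be the function field of a complex curve, and $A$ an abelian variety
over $F$ such that no simple factor of $A_{\overline F}$ is defined over
$\CC$. For every $\epsilon>0$ there is $c>0$ such that
$\hat h(P)\geq c\,[F(P):F]^{-2-\epsilon}$ for all non-torsion
$P\in A(\overline F)$.
\end{IntroTheorem}

Let us compare this with earlier work. Moriwaki's theorem has been extended
to globally valued fields by Hultberg \cite{Hu} and by Lin, Lu and Yap
\cite{LLY}. These papers, like that of Gao, Ge and K\"uhne \cite{GGK}, give
uniform height gaps for subvarieties of bounded degree that are not
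translates of abelian subvarieties. For translates there is no such gap, and
the field of definition must enter. This is the new part of our theorem.

For an arbitrary abelian variety of dimension $g$, the published bounds that
we know have an exponent growing with $g$. It is $2g+1+\epsilon$ over number
fields, by Masser's method (see \cite{Ma,GR}), and it is also linear in $g$ in
Looper's bound over fields with a product formula \cite{Lo}. The bounds of
Looper--Yap \cite{LY} and Gao--Gu \cite{GG} over function fields are uniform
in $A$, but weaker in the field of definition. The exponent $2$ was obtained
for elliptic curves by Hindry and Silverman \cite{HS,Si}, and for one part of
the height on abelian surfaces by Looper and Silverman \cite{LS}. We claim
nothing new for $g=1$. The analogue of Lehmer's conjecture predicts the
exponent $1$, which division points on elliptic curves show to be the best
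possible. We do not reach it.

The idea of the proof is as follows. In a complex fiber, the $D$ conjugates
of a small point form a set that is almost invariant under monodromy. The
monodromy $u$ at a bad fiber satisfies $u+u^{-1}=2$, which gives approximate
relations $x+x''\approx2x'$ among the conjugates. If the height is less than
$D^{-2-\epsilon}$, most of these relations hold with exponential precision
(\S3). This forces many differences of conjugates to be close to torsion
points (\S4), which contradicts the negativity of the zero section (\S2).

We use the Betti form as in \cite{CGHX}. Our computation with the Hodge norm
is of the kind made by Forni \cite{Fo}, and the use of its inverse as a drift
function follows Eskin and Margulis \cite{EM}. That almost invariant sets in
a torus should be explained by torsion points is the theme of \cite{BFLM}.

\section{Preliminaries}
\subsection{Arithmetic heights}
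Arakelov-theoretic terms have the meaning given to them in \cite{Mo1,Mo2}.
We keep $K$, $\overline B=(B;\overline H_1,\dots,\overline H_d)$, $A$ and $L$
as above.

\begin{Lemma}\label{lem:compare}
Let $z_1,\dots,z_d$ be a transcendence basis of $K$ with $d\geq1$, and put
$k=\QQ(z_1,\dots,z_{d-1})$. On $A(\Kb)$, the N\'eron--Tate height of the
function field $K/k$ is at most a constant times $\hB$.
\end{Lemma}

\begin{proof}
After a birational modification, $(z_1,\dots,z_{d-1})$ defines a morphism
$B\to\mathbb P^{d-1}_\ZZ$. For $i<d$ let $\overline H'_i$ be the pull-back of
$\OO(1)$ with the Fubini--Study metric, and let $\overline H'_d$ be the
trivial bundle with $\Vert1\Vert=e^{-1}$. These bundles are nef, and the
height that they define is a positive multiple of the height of $K/k$. By
bigness, $\overline H_i^{\otimes n}\succsim\overline H'_i$ for some $n$
\cite[\S2]{Mo1}. So \cite[Proposition~1.1(4)]{Mo2} gives the inequality for
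the naive heights of a nef model, and we pass to Tate's limit.
\end{proof}

The next lemma is the easy half of Zhang's inequality \cite{Zh}.

\begin{Lemma}\label{lem:zhang}
If $a>(\dim X+1)\hB(X)$, the points of height at most $a$ are Zariski dense
in $X$.
\end{Lemma}

\begin{proof}
We may assume that $X$ is defined over $K$. The canonical height is a uniform
limit of naive heights of nef models \cite[\S\S3.2, 4.2]{Mo2}. Adding a small
ample hermitian bundle makes such a model ample
\cite[Proposition~1.1(1)]{Mo2}, does not lower the heights of points, and
changes the height of $X$ arbitrarily little. So it suffices to treat the
naive height $h$ of an ample model.

Let $Y\subsetneq X$ be closed. The sections of norm less than one generate a
high power of the bundle, and fixed integral combinations of their high
powers again have norm less than one. Hence $\dim X$ such sections cut out
on $X$ a zero-cycle disjoint from $Y$. At each cut, the vertical components
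and the archimedean integral contribute non-negatively. Thus the mean height
of the points of this cycle is at most $(\dim X+1)h(X)$.
\end{proof}

\subsection{Degenerating families}\label{subsec:family}
From here until the end of \S3, $S$ is a smooth projective complex curve,
$F=\CC(S)$, and $A$ is a principally polarized, geometrically simple,
semistable abelian variety of dimension $g$ over $F$, with at least one bad
fiber. The letters $c$ and $C$ denote positive constants that depend only on
$A$ and on choices fixed in advance. The same holds for the constants in
$O(\cdot)$.

Let $\mathcal G\to S$ be the identity component of the N\'eron model,
$\mathfrak g$ its Lie algebra bundle, and $S^\circ$ the locus of good
reduction. We call the other points of $S$ cusps. The period map is not
constant, so $S^\circ$ is hyperbolic. Let $\alpha$ be its hyperbolic area
form, scaled to total area one. On every Riemann surface over $S^\circ$ we
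integrate against the pull-back of $\alpha$. We write
$\Delta f=i\partial\bar\partial f/\alpha$, and
$|\xi|^2=i\xi\wedge\bar\xi/\alpha$ for a $(1,0)$-form $\xi$.

Locally on $S^\circ$ the fibers are $\CC^g/(\ZZ^g+\Omega\ZZ^g)$. Put
$Y=\im\Omega$. The Hodge norm on $\mathfrak g$ is
$\Vert v\Vert^2={}^t\bar vY^{-1}v$. At a cusp take a parameter
$q=e^{2\pi i\tau}$ with $\tau=x+iy$. By the theory of degeneration \cite{FC},
\[
\Omega=\tau M+\Omega_0(q),\qquad c(yM+1)\leq Y\leq C(yM+1),
\]
where $M\neq0$ is integral, symmetric and positive semidefinite, $\Omega_0$
is holomorphic at $0$, and the coordinates of $\CC^g$ trivialize
$\mathfrak g$ across the cusp. With $Y_0=\im\Omega_0$ we get
\begin{equation}\label{eq:cusp}
Y^{-1}=O(1),\qquad yMY^{-1}=1-Y_0Y^{-1}=O(1).
\end{equation}
The form $\alpha$ is comparable to $y^{-2}dx\,dy$ there. We extend $y$ to a
continuous function $y\geq1$ on $S^\circ$.

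Write a local holomorphic section of $\mathfrak g$ as $v=\beta'+\Omega\beta$
with real vectors $\beta',\beta$, its Betti coordinates. Define
$(1,0)$-forms and a function by
\[
\eta=d\beta'+\Omega\,d\beta=dv-d\Omega\,\beta,\qquad
\xi=\tfrac i2\,d\Omega\,Y^{-1}\bar v,\qquad t=\Vert v\Vert^2 .
\]
The Chern connection of the Hodge norm sends $v$ to $\eta+\xi$.
Differentiating ${}^t\bar vY^{-1}v$ gives
\begin{equation}\label{eq:hodge}
|\partial t|^2\leq t\Vert\eta+\xi\Vert^2,\qquad
\Delta t=\Vert\eta+\xi\Vert^2+\Vert\xi\Vert^2,\qquad
\Vert\xi\Vert^2\leq Ct .
\end{equation}
In particular $\Delta\log t\geq\Vert\xi\Vert^2/t$.

Let $Z\to S$ be a connected covering of degree $n$ and $Q\in A(\CC(Z))$. The
form $\eta$ of a local logarithm of $Q$ does not depend on the logarithm, and
$\Vert\eta\Vert^2\alpha$ is a constant times the pull-back of the Betti form.
We have
\begin{equation}\label{eq:energy}
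\int_Z\Vert\eta\Vert^2\leq Cn\,\hat h(Q)
\end{equation}
(cf.\ \cite[\S\S2--3]{CGHX}). Indeed, the Betti form is the limit of
$4^{-j}[2^j]^*\omega$ for a Fubini--Study form $\omega$ on a projective
model, with locally uniform convergence of potentials, and mass can only drop
in the limit.

Fix a closed disc $U\subset S^\circ$. The Betti coordinates identify the
fibers over $U$ with one real torus $\TT=V/\Lambda$. We fix a norm on $V$ and
write $|x|$ for the distance from $x\in\TT$ to $0$. Let $\Gamma$ be the
monodromy group, and $u=1+N\in\Gamma$ the monodromy around one cusp. Then
$N\neq0$, $N^2=0$, and $\langle x,Nx'\rangle$ is symmetric and semidefinite,
where $\langle\,,\rangle$ is the polarization. Put $W=NV$.

\begin{Lemma}\label{lem:mono}
\begin{enumerate}
\item $\bigcap_{\gamma\in\Gamma}\ker(N\gamma)=0$.
\item Some power $u'=1+N'$ of a conjugate of $u$ in $\Gamma$ is such that
$\kappa=NN'|_W$ is diagonalizable, with real eigenvalues of absolute value
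greater than $4$.
\item The bundle $\mathfrak g$ on $S$ has a smooth hermitian metric
$|\cdot|_0$ with negative Griffiths curvature.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By Deligne \cite[4.2.6, 4.2.8]{De}, $\Lambda_\QQ$ is a semisimple
$\Gamma$-module, and the center of its endomorphism algebra has Hodge type
$(0,0)$. The intersection is the sum of the isotypic components on which $u$
is trivial. So it defines an abelian subvariety, which is proper and
therefore zero.

(2) The Zariski closure of $\Gamma$ is reductive, so $N$ belongs to an
$\mathfrak{sl}_2$-triple in its Lie algebra. The Weyl element $\gamma$ of the
triple satisfies $W\cap\gamma\ker N=0$. This condition is open, so it holds
for some $\gamma\in\Gamma$. Put $N'=\gamma N\gamma^{-1}$. The form
$(Nx,Nx')=\langle x,Nx'\rangle$ is definite on $W$, and
$(\kappa w,w')=\langle N'w,w'\rangle$ is symmetric and definite. Hence
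$\kappa$ is self-adjoint and invertible. Now replace $N'$ by a multiple.

(3) The Hodge metric has seminegative curvature, and is within a factor
$O(y)$ of a smooth metric. So the degree of a non-zero subbundle
$\mathfrak m$ is the integral of its curvature over $S^\circ$, and is at most
$0$. If it is $0$, then $\xi=0$ on $\mathfrak m$, and $\mathfrak m$ is spanned
by parallel sections. These have constant norm and $\eta=0$. They thus form a
subspace of $V$ on which $\Gamma$ acts by isometries. Unipotent elements act
trivially on it, contrary to (1). Hence every non-zero quotient bundle of
$\mathfrak g^\vee$ has positive degree. On a complex curve such a bundle is
ample \cite{Ha}, and an ample bundle has a Griffiths positive metric
\cite{Um}.
\end{proof}

Put $s=|v|_0^2$, and scale the metric so that
$\exp:\mathfrak g\to\mathcal G$ is injective on $\{s\leq3\}$. Let $\sigma$ be
a sufficiently small positive power of a smooth norm of the canonical section
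of the divisor of cusps. For $v\not\equiv0$ we then have
\begin{equation}\label{eq:metrics}
ct\leq s\leq Cyt,\quad \sigma s\leq Ct,\quad \Delta\log s\geq0,\quad
\Delta\log(\sigma s)\geq c\,1_U .
\end{equation}
We shall often use the convexity inequality
$(f_1+f_2)\Delta\log(f_1+f_2)\geq f_1\Delta\log f_1+f_2\Delta\log f_2$.

\subsection{A group with two unipotent generators}
Let $\TT_W$ be the subtorus $N\TT$, and put $\OO=\ZZ[\kappa]$. The
homomorphism
\[
\Pi:\TT\to\TT_W^2,\qquad x\mapsto(NN'x,\,Nx)
\]
transforms $u$ and $u'$ into
$\left(\begin{smallmatrix}1&\kappa\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.
Let $\Gamma_2\subset\SL_2(\OO)$ be generated by these two matrices, and let
$G_m$ be its image in $\SL_2(\OO/m\OO)$.

\begin{Lemma}\label{lem:group}
\begin{enumerate}
\item For every $n\geq2$ there are $n$ words of length $O(\log n)$ whose
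pairwise differences are isogenies of $\TT_W^2$.
\item A point of order $m$ in $\TT_W^2$ has an orbit with at least $cm^2$
elements.
\item Every element of $G_m$ is a word of length at most $C(\log 3m)^C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For each eigenvalue of $\kappa$ the two matrices freely generate a
Fuchsian group. As the eigenvalue has absolute value greater than $4$, the
only parabolic elements are conjugates of powers of the generators. So
distinct words $w,w'$ in the commutator subgroup satisfy
$\det(w-w')=2-\operatorname{tr}(w^{-1}w')\neq0$ for every eigenvalue. We take
the words in a fixed subgroup of rank two of the commutator subgroup.

(2) Since $\kappa$ is invertible, the logarithms of the generators generate
$\mathfrak{sl}_2(\QQ[\kappa])$ as a Lie algebra over $\QQ$. So $\Gamma_2$ is
Zariski dense in the simply connected semisimple group
$\operatorname{Res}_{\QQ[\kappa]/\QQ}\SL_2$. By strong approximation
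\cite{No}, its closure is open in $\SL_2(\OO\otimes\widehat\ZZ)$. Thus $G_m$
has bounded index, and it suffices to consider orbits of $\SL_2(\ZZ)$. A
suitable character of $\TT_W$ maps our point to a point of order $m$ in
$(\RR/\ZZ)^2$. The orbit of the latter has
$m^2\prod_{p\mid m}(1-p^{-2})\geq m^2/2$ elements.

(3) We use Salehi Golsefidy's theorem \cite{SG}. It states that, for a
finitely generated subgroup of $\operatorname{GL}_n(\ZZ)$ whose Zariski
closure is connected and perfect, and for fixed $j$, the Cayley graphs modulo
$r^j$, with $r$ square-free, are expanders. We pass to all moduli by the
Solovay--Kitaev argument, as in \cite{GS}.

The closure of $\Gamma_2$ contains the congruence subgroup of some level
$r_0^{j_0}$, with $r_0$ even and square-free and $j_0\geq3$. Let $r$ be the
product of the primes dividing $r_0m$, and $\ell_j$ the diameter of
$G_{r^j}$. Then $\ell_j=O(\log r)$ for each fixed $j$.

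Let $j\geq j_0$. Two elements congruent to $1+r^jX$ and $1+r^jX'$ modulo
$r^{2j}$ have commutator $1+r^{2j}[X,X']$ modulo $r^{3j}$. All
$X,X'\in\mathfrak{sl}_2(\OO)$ are realized in this way by words of length at
most $\ell_{2j}$. Every element of $2\,\mathfrak{sl}_2(\OO)$ is a sum of three
brackets. Hence an element that is trivial modulo $r^{2j+1}$ is a product of
three such commutators modulo $r^{3j}$. This gives
$\ell_{3j}\leq13\,\ell_{2j+1}$, and so $\ell_j\leq Cj^C\log r$ for all $j$.
Finally, $m$ divides $r^j$ for some $j=O(\log 3m)$.
\end{proof}

\section{Sections near the origin}
A non-zero section of small height is rarely close to the origin, whatever
its degree.

\begin{Proposition}\label{prop:repulsion}
Let $Z\to S$ be a connected covering of degree $n$, and let $Q$ be a non-zero
element of $A(\CC(Z))$. For $0<\rho\leq1/2$,
\[
\area\{z\in Z \text{ over } U : |Q(z)|^2\leq\rho\}
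\leq Cn\bigl(\rho\log(1/\rho)+\hat h(Q)/\rho\bigr).
\]
\end{Proposition}

\begin{proof}
We may assume that $\rho$ is small. Put $h=\hat h(Q)$. We work on the open
subset of $Z$, points over cusps included, where $Q=\exp v$ with $s<3$. The
section $v$ has isolated zeros. The subset $\{s\leq2\}$ is compact, because
$\mathcal G\times_SZ$ is open in the N\'eron model over $Z$. Let $\nu$ be the
norm of the covariant derivative of $v$ for $|\cdot|_0$, and put
\[
G=t+\rho s,\qquad f=\log G,\qquad
\EE=\frac{\Vert\eta\Vert^2+\rho\nu^2+\rho s}{G+\rho}.
\]
The function $f$ is subharmonic. In integrals, $\Delta f$ stands for its
Riesz measure, including any point masses.

\begin{Claim}\label{cl:cusp}
There is a constant $C_1$ such that the integral of $\nu^2$ over
$\{s\leq2,\ y\geq C_1/\rho\}$ is at most $Cn(\rho+h/\rho)$.
\end{Claim}

Over the neighborhood of a cusp we use the Euclidean gradient $\nabla$ and
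Laplacian $\nabla^2$ in $\tau$. Let $\beta$ be the second Betti coordinate of
$Q$, which is defined modulo $\ZZ^g$. Put $e={}^t\nabla\beta\,Y\,\nabla\beta$.
Since $\im\eta=Yd\beta$, we have $\int e\,dx\,dy\leq Cnh$. Moreover
$|\nabla\beta|^2+y|M\nabla\beta|^2\leq Ce$.

Where $M\beta$ has a representative $b$ modulo $\ZZ^g$ with $|b|<1/2$, put
$w=yb$. Both $Y$ and $Y\beta$ are harmonic, so
$Y\nabla^2\beta=-2\nabla Y\cdot\nabla\beta$. Therefore
\[
\nabla^2w=2Y_0Y^{-1}M\,\partial_y\beta-2yMY^{-1}\,\nabla Y_0\cdot\nabla\beta,
\]
and \eqref{eq:cusp} gives $|\nabla^2w|\leq C\sqrt e/y\leq C(e+y^{-2})$. Put
\[
R=\sqrt{1+|w|^2},\qquad p=\rho y,\qquad \psi=p\,(1-R/p)_+^2 .
\]
The function $\psi$ is supported in $\{|b|\leq\rho,\ y\geq1/\rho\}$. Extended
by zero, it has a locally Lipschitz gradient. As $p$ is harmonic,
\[
\nabla^2\psi=-2(1-R/p)\nabla^2R+2p\,|\nabla(R/p)|^2
\quad\text{where } R<p .
\]
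Here $\nabla^2R\geq|\nabla w|^2/R^3-|\nabla^2w|$. Also $\rho R/p$ is the norm
of the vector $(1/y,b)$, so
$|\nabla(R/p)|^2\leq\rho^{-2}(y^{-4}+|\nabla b|^2)$. Hence
\[
\nabla^2\psi\leq-2(1-R/p)_+\frac{|\nabla w|^2}{R^3}
+C(e/\rho+y^{-2})\,1_{y\geq1/\rho}.
\]
Sum $\psi$ over the sheets and integrate over $0\leq x\leq1$. The resulting
function of $y$ is non-negative and vanishes for $y\leq1/\rho$, so its
derivative cannot stay below a negative constant as $y\to\infty$. It follows
that
\[
\int(1-R/p)_+\frac{|\nabla w|^2}{R^3}\,dx\,dy\leq Cn(h/\rho+\rho).
\]
On $\{s\leq2\}$ the vector $\beta=Y^{-1}\im v$ is bounded and
$M\beta=O(1/y)$. So $w=\im v-Y_0\beta$ is bounded there, and $R/p\leq1/2$ if
$y\geq C_1/\rho$ with $C_1$ large. Finally
$|dv/d\tau|^2=|\nabla\im v|^2\leq C(|\nabla w|^2+e+y^{-2})$, and the
connection form of $|\cdot|_0$ is $O(|dq|)$. The claim follows.

\begin{Claim}\label{cl:error}
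$\int_{s\leq2}\EE\leq Cn(\rho\log(1/\rho)+h/\rho)$.
\end{Claim}

The first term of $\EE$ is at most $\Vert\eta\Vert^2/\rho$, to which
\eqref{eq:energy} applies. The third is at most $C\min(1,\rho y)$, whose
integral is $O(n\rho\log(1/\rho))$. From $dv=\eta+d\Omega\,Y^{-1}\im v$ and
\eqref{eq:cusp} we get $\nu^2\leq C(y\Vert\eta\Vert^2+s)$. So for
$y\leq C_1/\rho$ the second term is dominated by the other two. For larger
$y$ it is at most $\nu^2$, and we use Claim~\ref{cl:cusp}.

\begin{Claim}\label{cl:flux}
$\int_{G\leq\rho}\Delta f\leq C\int_{s\leq2}\EE$.
\end{Claim}

Put $\theta=\rho/(G+\rho)$, $\phi=f-\log(G+\rho)$ and
$\mu=\Vert\eta\Vert+\sqrt\rho\,\nu$. By \eqref{eq:hodge} and
\eqref{eq:metrics},
\[
\Delta f\geq\Vert\xi\Vert^2/G,\qquad
|\partial f|\leq(\Vert\xi\Vert+\mu)/\sqrt G .
\]
Hence $|\partial f|^2\leq(1-\theta/2)^{-1}\Delta f+2\mu^2/(\theta G)$, and
\[
\Delta\phi=\theta\Delta f-\theta(1-\theta)|\partial f|^2
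\geq\frac{\theta^2}{2}\Delta f-\frac{2\mu^2}{G+\rho}
\geq\frac{\theta^2}{2}\Delta f-4\EE .
\]
This also holds for the point masses, since the bounded subharmonic function
$\log(G+\rho)$ has none.

Let $\chi$ be a smooth function of $s$ with values in $[0,1]$, equal to $1$
for $s\leq1$ and to $0$ for $s\geq2$. Where $1\leq s\leq2$ we have
$G\geq\rho$, and so
\[
|\phi|\leq2\theta,\quad |\partial\phi|\leq\theta(C+\mu/\sqrt G),\quad
|\partial\chi|\leq C\nu,\quad |\Delta\chi|\leq C(\nu^2+1).
\]
Thus $|\phi\Delta\chi|+|\partial\chi||\partial\phi|\leq C\EE$. Now use
$\int\Delta(\chi\phi)=0$, and note that $\chi=1$ and $\theta\geq1/2$ on
$\{G\leq\rho\}$. This proves the claim.

\medskip
To finish, put $f'=\log(G+\sigma s)$. By \eqref{eq:metrics},
$0\leq f'-f\leq C_2$ and $\Delta f'\geq c\,1_U$. For $0<a<1$, the set where
$f'-2f+\log\rho>C_2+a$ lies in $\{G\leq\rho\}$ and contains
$\{G\leq e^{-C_2-1}\rho\}$. For almost every $a$ its boundary is smooth and
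avoids the singular points of $f$ and $f'$. Green's formula then shows that
the integral of $\Delta f'-2\Delta f$ over this set is at most zero. So the
area of $\{G\leq e^{-C_2-1}\rho\}$ over $U$ is at most
$C\int_{G\leq\rho}\Delta f$. Over $U$ the function $G$ is comparable to
$|Q|^2$. We apply the last two claims and rescale $\rho$.
\end{proof}

\section{The conjugates of a small point}
Fix $0<\epsilon\leq1$ and a finite subset $\Sigma$ of $\Gamma$. For an
integer $D$ put
\[
\delta=D^{-1-\epsilon},\qquad T=\lfloor D^{\epsilon/(6g+10)}\rfloor .
\]
The symbol $o(\cdot)$ refers to $D\to\infty$.

\begin{Proposition}\label{prop:config}
Let $P\in A(\overline F)$ have $D$ conjugates, pairwise distinct modulo
torsion, and assume $\hat h(P)\leq\delta^2$. If $D$ is large, there are points
$x_1,\dots,x_D\in\TT$, permutations $\pi_\gamma$ $(\gamma\in\Sigma)$ of the
indices, and a set $E$ of $O(D/T)$ indices with the following properties.
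\begin{enumerate}
\item $|x_{\pi_\gamma i}-\gamma x_i|\leq T\delta$ for $i\notin E$ and
$\gamma\in\Sigma$.
\item If $i,i',i''\notin E$ and $|x_i+x_{i''}-2x_{i'}|\leq T^2\delta$, then
$|x_i+x_{i''}-2x_{i'}|\leq e^{-T}$.
\item Let $R_m$ be the number of pairs $i\neq i'$ with
$|m(x_i-x_{i'})|^2\leq m\delta$. Then $\sum_{m\leq D}m^{-2}R_m\leq D/T$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $Z\to S$ be the covering with function field $F(P)$. For $b\in U$ not a
branch value, let $x_1,\dots,x_D$ be the values of $P$ over $b$. We show that
each property can be achieved for all $b\in U$ outside a set of area $o(1)$.

\medskip
(1) Lift $U$ to the universal covering of $S^\circ$. In the isometry group of
this covering, join the identity to a deck transformation that gives the
monodromy $\gamma$. Applying this path to $b$ gives a loop at $b$, which
avoids the branch values for almost all $b$. Continuation along it permutes
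the sheets; this is $\pi_\gamma$. The quantity
$|x_{\pi_\gamma i}-\gamma x_i|$ is bounded by the variation of the Betti
coordinates along the lifted loop, hence by a constant times the integral of
$\Vert\eta\Vert$. By the Cauchy--Schwarz inequality, Fubini's theorem and
\eqref{eq:energy},
\[
\int_U\sum_i|x_{\pi_\gamma i}-\gamma x_i|^2\leq CD\delta^2 .
\]
Outside a set of area $O(1/T)$ the sum is at most $TD\delta^2$. Then at most
$D/T$ of its terms exceed $T^2\delta^2$.

\medskip
(3) For distinct conjugates $P',P''$, the point $m(P'-P'')$ is non-zero and
has height at most $4m^2\delta^2$. Apply Proposition~\ref{prop:repulsion} with
$\rho=m\delta$ on each component of $Z\times_SZ$ other than the diagonal. We
get $\int_UR_m\leq CD^2m\delta\log D$. So the integral of the sum in (3) is
$O(D^{1-\epsilon}\log^2D)=o(D/T)$.

\medskip
(2) Call a triple \emph{intermediate} if
$e^{-T}<|x_i+x_{i''}-2x_{i'}|\leq T^2\delta$. For each $b$ choose, measurably
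in $b$, a maximal family of intermediate triples no two of which share an
index. Every intermediate triple meets this family, so we may put its indices
into $E$. It suffices to show that the integral over $U$ of the size of the
family is less than $D/T^2$.

Remove the branch values from $S^\circ$. Let $\widetilde Z$ be the covering
whose points over $b$ consist of a triple of points of $Z$ over $b$ and a
logarithm $v\in\mathfrak g_b$ of $x_i+x_{i''}-2x_{i'}$. The chosen triples,
with their smallest logarithms, form a set $\mathcal R\subset\widetilde Z$.
Suppose that $\area(\mathcal R)\geq D/T^2$.

Brownian motion on $S^\circ$ with generator $\Delta$ almost surely avoids the
branch values. It lifts to a process $(z_r)_{r\geq0}$ on $\widetilde Z$,
which is reversible for the area measure. Let $t$ and $\eta$ belong to the
tautological section $v$, and put
\[
\rho=T^5\delta^2,\qquad
I_r=\rho^{-1}\int_0^r\Vert\eta\Vert^2(z_{r'})\,dr' .
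\]
By \eqref{eq:hodge} and the inequality
$\Vert\eta+\xi\Vert^2\leq(t+\rho)(\Vert\xi\Vert^2/t+\Vert\eta\Vert^2/\rho)$,
\[
(t+\rho)\,\Delta\frac1{t+\rho}
\leq\frac{t\Vert\eta+\xi\Vert^2-(t+\rho)\Vert\xi\Vert^2}{(t+\rho)^2}
\leq\frac{\Vert\eta\Vert^2}{\rho}.
\]
Also $\Delta t\leq(C+2\Vert\eta\Vert^2/\rho)(t+\rho)$. By It\^o's formula,
\begin{equation}\label{eq:super}
\frac{e^{-I_r}}{t(z_r)+\rho}\qquad\text{and}\qquad
(t(z_r)+\rho)\,e^{-Cr-2I_r}
\end{equation}
are positive supermartingales.

Start the process from the uniform probability on $\mathcal R$. We check that
each of the following events has probability $1-o(1)$.

(a) \emph{$I_{T^2}\leq1$, and $y(z_n)\leq T^5$ for all integers
$0\leq n\leq T^2$.} Each of the three projections $\mathcal R\to Z$ is
injective. So the law of each projection of $z_0$ is at most $T^2$ times the
uniform probability on $Z$. That probability is stationary, so the same bound
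holds at all times. By \eqref{eq:energy} the expectation of $I_{T^2}$ is
$O(1/T)$. For each $n$, the probability that $y(z_n)>T^5$ is $O(T^{-3})$.

(b) \emph{The first time $r_1$ with $t(z_{r_1})=1$ is at most $T^2-1$.} The
function $f=\log(t+\sigma s)$ satisfies $\Delta f\geq c\,1_U$ and
$f(z_0)\geq-2T-C$, and it is at most $C$ until time $r_1$. Therefore the
expected time spent over $U$ before $r_1$ is $O(T)$. On the other hand, by
the mean ergodic theorem the time spent over $U$ before $T^2-1$ is at least
$cT^2$ with probability $1-o(1)$. This is uniform in the starting point in
$U$, because the law on $S^\circ$ at time $1$ has a density bounded in $L^2$.

(c) \emph{$T^{-1}\leq t(z_n)\leq T$ for the first integer $n\geq r_1$.} This
follows from (a), (b) and Markov's inequality for the supermartingales
\eqref{eq:super}, restarted at time $r_1$.

Put $\mathcal H=\{y\leq T^5,\ T^{-1}\leq t\leq T\}$. We have shown that, with
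probability at least $1/2$, some integer $1\leq n\leq T^2$ satisfies
$z_n\in\mathcal H$ and $I_n\leq1$. Reversing time, we obtain
\[
\tfrac12\area(\mathcal R)\leq\sum_{n=1}^{T^2}\int_{z\in\mathcal H}
\operatorname{Prob}_z\{z_n\in\mathcal R,\ I_n\leq1\}.
\]
On $\mathcal R$ we have $t\leq\rho$. So by the first supermartingale each of
these probabilities is $O(\rho T)$. By \eqref{eq:metrics}, non-zero periods
satisfy $t\geq c/y$. Thus a triple has $O(T^{6g})$ logarithms in
$\mathcal H$, and $\area(\mathcal H)=O(T^{6g}D^3)$. Altogether
\[
\area(\mathcal R)\leq CT^{6g+8}D^3\delta^2\leq CD^{1-\epsilon}/T^2,
\]
which is a contradiction for large $D$.
\end{proof}

\section{A lower bound over a complex function field}

\begin{Theorem}\label{thm:geom}
Let $A$ be an abelian variety over $F=\CC(S)$ such that no simple factor of
$A_{\overline F}$ is defined over $\CC$. For every $\epsilon>0$ there is
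$c>0$ such that $\hat h(P)\geq c\,[F(P):F]^{-2-\epsilon}$ for all non-torsion
$P\in A(\overline F)$.
\end{Theorem}

\begin{proof}
We prove the bound with $2\epsilon$ in place of $\epsilon$, for
$\epsilon\leq1$. After a finite extension of $F$, an isogeny and a projection
to a factor, we may assume that $A$ is geometrically simple, principally
polarized and semistable. By the Lang--N\'eron theorem, $\hat h(P)>0$.

Put $D=[F(P):F]$. If $P$ extends to a section of $\mathcal G$, then
$D\hat h(P)$ is the degree of a line bundle, so $\hat h(P)\geq1/D$. This
settles the case without bad fibers. Applied to a bounded multiple of $P$, it
also settles the case of bounded $D$. So we are in the setting of
\S\ref{subsec:family}.

Suppose that exactly $n$ conjugates of $P$ are congruent to $P$ modulo
torsion. Their sum has height $n^2\hat h(P)$, and it has $D/n$ conjugates,
pairwise distinct modulo torsion. The bound for the sum implies the bound
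for $P$.

Choose $\Sigma$ so that it contains $u$ and $u'$ and satisfies
$\bigcap_{\gamma\in\Sigma}\ker(N\gamma)=0$. It remains to show that the data
of Proposition~\ref{prop:config} cannot exist for large $D$. We refer to
their properties as (1), (2) and (3).

Let $\mathbb F$ be the free group on $\su,\su'$. It acts on the indices
through $\pi_u,\pi_{u'}$, on $\TT$ through $u,u'$, and on $\TT_W^2$ through
$\Gamma_2$. We call $\su^{\pm1},\su'^{\pm1}$ its letters. After adding
$\pi_uE$ and $\pi_{u'}E$ to $E$, we have
\begin{equation}\label{eq:pseudo}
x_{\sa i}=\sa x_i+O(T\delta)\qquad\text{for every letter $\sa$ and }i\notin E .
\end{equation}
For $f=\sum f_ww\in\ZZ[\mathbb F]$ put $x(f,i)=\sum f_wx_{wi}$. We call
$w(\sa-2+\sa^{-1})w'$ a \emph{basic element}, where $\sa$ is a letter. Its
length is one more than the sum of the lengths of the words $w$ and $w'$.

\begin{Claim}\label{cl:basic}
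If $f$ is basic of length $l$, then $|x(f,i)|\leq e^{-T}$ for all but
$O(lD/T)$ indices $i$.
\end{Claim}

Discard those $i$ for which one of the $O(l)$ indices met below lies in $E$.
The element $\sa-2+\sa^{-1}$ acts as zero on $\TT$. So for $w=1$ we have
$x(f,i)=O(T\delta)$ by \eqref{eq:pseudo}, and (2) improves this to $e^{-T}$.
If we multiply $w$ on the left by one more letter, \eqref{eq:pseudo} gives
the bound $O(e^{-T}+T\delta)\leq T^2\delta$, and (2) again improves it to
$e^{-T}$. The claim follows by induction.

\medskip
Put $\sz_j=\su^j\su'+\su'^{-1}\su^{-j}-2$ and $\sz=\sz_1$. Modulo basic
elements we have $(\su-1)^2=(\su'-1)^2=0$. So $\sz$ is congruent to
$(\su-1)(\su'-1)+(\su'-1)(\su-1)$, and it is central in the quotient ring.
Moreover
\[
\su^j-1-j(\su-1)=\sum_{l=1}^{j-1}(j-l)\,\su^l(\su-2+\su^{-1}),
\]
and likewise for $\su^{-1}$. Hence $\sz_j-j\sz$ is a combination of $O(j)$
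basic elements, with lengths and coefficients $O(j)$.

We use $\sz$ to make \eqref{eq:pseudo} far more precise. Put
$J=\lfloor T^{1/4}\rfloor$. Let $k$ be an integer, to be fixed in terms of
$A$ and $\epsilon$, and put $x'_i=x(\sz^k,i)$.

\begin{Claim}\label{cl:smooth}
For $i$ outside a set $E_1\supset E$ of $O(D/\sqrt T)$ indices, and for every
letter $\sa$,
\[
x'_{\sa i}=\sa x'_i+O(J^{-k}),\qquad
\Pi x'_i=\kappa^k\Pi x_i+O(T\delta).
\]
\end{Claim}

The second estimate follows from \eqref{eq:pseudo}, because
$\Pi(NN'+N'N)=\kappa\Pi$. For the first, let $\zeta_i\in V$ be the smallest
lift of $x_{\sa i}-\sa x_i$ if $i\notin E$, and zero otherwise. Put
$\zeta(f,i)=\sum f_w\zeta_{wi}$.

Let $f$ be basic of length $l$. For all but $O(lD/T)$ indices, $\zeta(f,i)$ is
a small lift of $x(\sa f,i)-\sa x(f,i)$. It is therefore $O(e^{-T})$, by
Claim~\ref{cl:basic}. Now
\[
\sz_J^k-J^k\sz^k=\sum_{l=0}^{k-1}\sz_J^l\,(\sz_J-J\sz)\,(J\sz)^{k-1-l}
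\]
is a combination of $O(J)$ basic elements of length $O(J)$, with coefficients
$O(J^k)$. So for all but $O(J^2D/T)$ indices,
\[
J^k\zeta(\sz^k,i)=\zeta(\sz_J^k,i)+O(J^{k+1}e^{-T})=O(1).
\]
This is an equation in the vector space $V$, so we may divide by $J^k$.
Finally, for all but $O(D/T)$ indices,
\[
x'_{\sa i}-\sa x'_i=x(\sz^k\sa-\sa\sz^k,\,i)+\zeta(\sz^k,i)\quad\text{in }\TT ,
\]
and $\sz^k\sa-\sa\sz^k$ is a fixed combination of basic elements. This proves
the claim.

\begin{Claim}\label{cl:torsion}
For suitable constants $k$, $C_0$ and $n_0\in\ZZ_{>0}$, there is a set
$E_2\supset E_1$ of $O(D\log D/\sqrt T)$ indices with the following property.
To each $i\notin E_2$ belongs a torsion point $t_i\in\TT_W^2$ of order
$m_i\leq D^{C_0}$, such that $t_{\sa i}=\sa t_i$ whenever
$i,\sa i\notin E_2$, and
\begin{equation}\label{eq:order}
|n_0m_iNx_i|+|n_0m_iN'x_i|=O(m_iT\delta).
\end{equation}
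\end{Claim}

Take $4D$ words as in Lemma~\ref{lem:group}(1). The letters of a word $w$
trace a path from $i$ to $wi$. For each $w$, this path meets $E_1$ for only
$O(|E_1|\log D)$ indices $i$. So outside a set $E_2$ of the stated size, at
least $2D$ of the paths from $i$ avoid $E_1$. Two of them, for words $w$ and
$w'$, have the same end.

By Claim~\ref{cl:smooth}, $(w-w')\Pi x'_i=O(D^CJ^{-k})$. The isogeny $w-w'$
has entries at most $D^C$. So $\Pi x'_i$ is within $O(D^{C_0}J^{-k})$ of a
torsion point $t_i$ of order at most $D^{C_0}$. Here $C_0\geq1$ does not
depend on $k$. We now fix $k$ so that $J^k\geq D^{4C_0}$ for large $D$.
Distinct torsion points of order at most $D^{C_0}$ are at distance at least
$cD^{-2C_0}$, whence $t_{\sa i}=\sa t_i$.

We also get $\kappa^k\Pi x_i=t_i+O(T\delta)$. Since $\kappa$ is invertible,
$N$ maps $N'V$ isomorphically onto $W$. So the kernel of $\kappa^k\Pi$ on $V$
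is $\ker N\cap\ker N'$. Hence, for some $n_0$, the endomorphisms $n_0N$ and
$n_0N'$ of $\TT$ factor through $\kappa^k\Pi$. This gives \eqref{eq:order}.

\begin{Claim}\label{cl:bounded}
There is a constant $m_0$ such that $m_i\leq m_0$ for all but $o(D)$ indices.
\end{Claim}

Put $I_m=\{i\notin E_2: m_i=m\}$. Let $\partial I_m$ be the set of
$i\in I_m$ that some letter sends into $E_2$. Then
$\sum_m|\partial I_m|\leq4|E_2|$. By Lemma~\ref{lem:group}(3) we can represent
each element of $G_m$, for $m\leq D^{C_0}$, by one word of length at most
$\ell=C(\log D)^C$.

A path starting in $I_m$ stays in $I_m$ until it meets $E_2$. So, for a given
word, at most $\ell|\partial I_m|$ of the paths starting in $I_m$ meet $E_2$.
Call $i\in I_m$ \emph{good} if the path from $i$ avoids $E_2$ for at least
half of the elements of $G_m$. At most $8\ell|E_2|=o(D)$ indices outside
$E_2$ fail to be good.

Let $i\in I_m$ be good. For the words $w$ just mentioned we have
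$t_{wi}=wt_i$. These points fill at least half of the orbit of $t_i$. By
Lemma~\ref{lem:group}(2), there are thus at least $cm^2$ distinct indices
$wi$. In particular $m=O(\sqrt D)$. A step of the path from an index $j$
changes $x_j$ by $\pm Nx_j$ or $\pm N'x_j$, up to $O(T\delta)$. So
\eqref{eq:order} gives
\[
|n_0m(x_{wi}-x_i)|=O(\ell mT\delta)\leq\sqrt{n_0m\delta}
\]
for large $D$. Hence each good $i\in I_m$ contributes at least $cm^2-1$ to
$R_{n_0m}$, and $n_0m\leq D$. Take an integer $m_0$ with $cm_0^2\geq2$. By
(3), only $O(D/T)$ good indices have $m_i>m_0$. This proves the claim.

\medskip
Put $n_1=n_0\,m_0!$. By Claim~\ref{cl:bounded} and \eqref{eq:order}, we have
$n_1Nx_i=O(T\delta)$ for all but $o(D)$ indices. By (1), the same holds for
$n_1N\gamma x_i$ with $\gamma\in\Sigma$. The maps $N\gamma$ have no common
kernel on $V$. So there is a fixed positive integer $n_2$ with
$n_2x_i=O(T\delta)$ for all but $o(D)$ indices. Then $R_{n_2}\geq D^2/2$,
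which contradicts (3).
\end{proof}

\section{Subvarieties of small height over a finitely generated field}
We return to $K$, $\overline B$, $A$ and $L$ as in the Introduction, and treat
points first.

\begin{Proposition}\label{prop:points}
For every $\epsilon>0$ there is $c>0$ such that
$\hB(x)\geq c\,[K(x):K]^{-2-\epsilon}$ for all $x\in A(\Kb)$ that do not come
from $\Qb$.
\end{Proposition}

\begin{proof}
We may enlarge $K$, and replace $A$ by an isogenous variety. So we may assume
that $A$ is geometrically simple and principally polarized, and that $d\geq1$.
Let $z_1,\dots,z_d$ be a transcendence basis, and let $k_j$ be the algebraic
closure in $\Kb$ of $\QQ(z_l:l\neq j)$. An element of $k_j$ is killed by
$\partial/\partial z_j$, so $\bigcap_jk_j=\Qb$. By Lemma~\ref{lem:compare} it
suffices to bound from below the geometric height over one of the function
fields $Kk_j/k_j$.

If $A_{\Kb}$ is not defined over $\Qb$, its moduli point is not defined over
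some $k_j$. We embed this $k_j$ in $\CC$ and apply Theorem~\ref{thm:geom}.

Otherwise we may assume that $A$ and $L$ are defined over a number field.
Then $x\notin A(k_j)$ for some $j$. So $x$ is a non-constant morphism from a
curve over $k_j$ to $A$. The pull-back of $L$ has degree at least one, and
the geometric height is at least $c/[K(x):K]$.
\end{proof}

\begin{Theorem}\label{thm:main}
For all $\epsilon>0$ and $d_0\geq1$ there is $c>0$ with the following
property. Let $X$ be a subvariety of $A_{\Kb}$ with $\deg_LX\leq d_0$. Assume
that $\hB(X)\leq c\,D(X)^{-2-\epsilon}$, or that the points of height at most
$c\,D(X)^{-2-\epsilon}$ are Zariski dense in $X$. Then $X$ is the translate of
an abelian subvariety by a point that comes from $\Qb$.

If no simple factor of $A_{\Kb}$ is defined over $\Qb$, each of the two
assumptions holds if and only if $X$ is a torsion coset.
\end{Theorem}

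\begin{proof}
By Lemma~\ref{lem:zhang} it suffices to treat the second assumption. Put
$e=\dim X$.

We first show that $X$ is a translate of an abelian subvariety. Uniformity of
this kind goes back to Bombieri and Zannier \cite{BZ}, and we include a proof.
The subvarieties $X'$ of dimension $e$ and degree at most $d_0$ form finitely
many algebraic families. Take $m$ larger than the dimensions of the parameter
spaces. The closure $Y\subset A^m$ of the union of all the $X'^m$ then has
dimension less than $m(e+1)$.

By \cite[Theorem~5.1]{Mo2} and noetherian induction, the points of $Y$ of
sufficiently small height lie in finitely many torsion cosets contained in
$Y$. If $c$ is small, $X^m$ lies in one of them. That coset contains a
translate of $A'^m$, where $A'$ is the abelian subvariety generated by $X-X$.
Hence $\dim A'<e+1$, and $X$ is a translate of $A'$.

Only finitely many abelian subvarieties have degree at most $d_0$. After a
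fixed finite extension of $K$ we may assume that all of them are defined over
$K$. The image of $X$ in $A/A'$ is then a point of degree at most $D(X)$ and
of height at most $Cc\,D(X)^{-2-\epsilon}$. If $c$ is small, it comes from
$\Qb$ by Proposition~\ref{prop:points}. The map $A\to A/A'$ has a section up
to isogeny, so this point lifts to a point of $X$ that comes from $\Qb$.

If $A_{\Kb}$ has no simple factor defined over $\Qb$, such a point is torsion.
Conversely, a torsion coset has height zero and a dense set of torsion points
\cite[Theorem~5.1]{Mo2}.
\end{proof}

\end{document}
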